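\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\Prob{\mathbb P}
\def\cR{\mathcal R}
\def\cM{\mathcal M}
\def\one{\mathbf 1}
\def\om{\omega}
\def\diam{\operatorname{diam}}

\begin{document}

\title{The order of growth in Moser's lattice point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
For a convex body $K\subset\R^2$, let $N_K(\theta,z)$ be the number of points of the rotated and translated lattice $\theta\Z^2+z$ in $K$, and put
$$f_+(A)=\inf_{|K|=A}\ \sup_{\theta,z}\big(N_K(\theta,z)-A\big),\qquad
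f_-(A)=\inf_{|K|=A}\ \sup_{\theta,z}\big(A-N_K(\theta,z)\big).$$
Answering a question of L.~Moser, Beck showed that $f_\pm(A)\ge A^{1/9}$ for large $A$. We prove that both functions are comparable to $A^{1/4}$. Thus every convex body of large area $A$ can be moved to cover $A+cA^{1/4}$ lattice points, while some convex bodies cover $A+O(A^{1/4})$ lattice points in every position. We also construct a single convex body, with continuous positive curvature, whose dilates by $r$ have lattice point error $O(r^{1/2}(\log r)^{1/4})$ in every position. This bound is optimal, and it establishes the analogue of the Gauss circle conjecture for that body. The setup resembles the group action method used by Greenleaf, Iosevich and Mkrtchyan to find similar configurations in thin sets.
\end{abstract}

\section{Introduction}\label{sec intro}

Blichfeldt \cite{Bl14} showed that a planar set of area $A$ has a translate containing at least $A$ points of $\Z^2$. Indeed, $A$ is the average count over all translates. Translations alone can do no better, as a half-open square of integer side shows. L.~Moser asked whether allowing rotations forces a gain which tends to infinity with $A$. Beck \cite{B88a,B88b} proved that it does for convex sets: if $A$ is large, every convex set of area $A$ can be placed so as to cover at least $A+A^{1/9}$ lattice points, and also so as to cover at most $A-A^{1/9}$.

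This left open the true size of the gain, for which the disc suggests $A^{1/4}$. Here we prove that $A^{1/4}$ is the exact order. We first fix the quantities involved.

\begin{definition}\label{def main}
Let $K\subset\R^2$ be a convex body, that is, a compact convex set with interior points, and let $|K|$ be its area. We identify a rotation $\theta$ with its angle.

(i) Let $\lambda_\theta$ be the push-forward, under $(u,v)\mapsto u-\theta v$, of the product of Lebesgue measure on $K$ and counting measure on $\Z^2$. Its density is
$$N_K(\theta,z)=\sum_{v\in\Z^2}\one_K(z+\theta v).$$

(ii) The \emph{excess}, \emph{deficit} and \emph{discrepancy} of $K$ are
$$D_+(K)=\sup_{\theta,z}N_K(\theta,z)-|K|,\quad D_-(K)=|K|-\inf_{\theta,z}N_K(\theta,z),\quad D=\max(D_+,D_-).$$

(iii) \emph{Moser's functions} are $f_\pm(A)=\inf\{D_\pm(K):\ |K|=A\}$.
\end{definition}

Write $e(t)=e^{2\pi it}$ and $\widehat F(\xi)=\int F(x)e(-x\cdot\xi)\,dx$. The density of $\lambda_\theta$ is periodic, and unfolding gives
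\begin{equation}\label{eqn coeff}
\int_{\theta[0,1)^2}N_K(\theta,z)\,e(-\theta m\cdot z)\,dz=\widehat{\one_K}(\theta m),\qquad m\in\Z^2 .
\end{equation}
In particular, $\lambda_\theta$ gives mass $|K|$ to a period cell, whatever $\theta$ is.

We know of no improvement of Beck's work on lower bounds for $f_\pm$. Lower bounds of square root size are available if one averages over dilations \cite{B87}, or fixes a smooth body and lets it grow \cite{BCGT15}. Neither applies to Moser's problem, in which dilation is forbidden and the shape may vary with $A$.

An upper bound for $f_\pm$ calls for a body whose error is small in \emph{every} position. Kendall \cite{K48} showed that the dilate by $r$ of a smooth body of positive curvature has error $O(r^{1/2})$ in mean square. The uniform bound of Huxley \cite{H03} for such bodies is $O(r^{131/208+\epsilon})$, which gives $f_\pm(A)=O(A^{131/416+\epsilon})$. A uniform bound $O(r^{1/2+\epsilon})$ for the disc would contain the Gauss circle conjecture.

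The first two of the following theorems show that
$$cA^{1/4}\le f_\pm(A)\le CA^{1/4}\qquad\text{for all large }A.$$

\begin{theorem}\label{main1}
There are absolute constants $c,A_0>0$ such that every convex body with $|K|\ge A_0$ satisfies
$$\min\big(D_+(K),D_-(K)\big)\ \ge\ c\,\min\big(|K|,(\diam K)^{1/2}\big)\ \ge\ c\,|K|^{1/4}.$$
\end{theorem}

\begin{theorem}\label{main2}
There is an absolute constant $C$ such that, for every $A\ge1$, some smooth convex body $K$ of area $A$ satisfies
$$\big|N_K(\theta,z)-A\big|\le CA^{1/4}\qquad\text{for all }\theta,z .$$
\end{theorem}

In Thm.~\ref{main2} the shape changes with $A$. Keeping it fixed costs a precise power of the logarithm.

\begin{theorem}\label{main3}
Let $1/2\le\sigma<1$. There is a convex body $K$, whose boundary is of class $C^{2,\sigma}$ and has positive curvature, such that
$$D(rK)\le C_K\,r^{1/2}(\log r)^{1/4}\qquad\text{for all }r\ge2 .$$
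For no convex body with such a boundary is $D(rK)=o\big(r^{1/2}(\log r)^{1/4}\big)$.
\end{theorem}

\begin{remark}
The body in Thm.~\ref{main3} is a random perturbation of the disc, and the perturbation can be made arbitrarily small in $C^{2,\sigma}$. To our knowledge, no convex body with continuous positive curvature was previously known to have error $O(r^{1/2+\epsilon})$, even in one position. The last assertion of the theorem is an adaptation of the $\Omega$-results of Hardy \cite{Ha16} and Nowak \cite{N85}, and is included to show sharpness.
\end{remark}

\begin{remark}
Our framework resembles that of Greenleaf, Iosevich and Mkrtchyan \cite{GIM21}, who build on \cite{GILP15}. They push a product measure forward under $(u,v)\mapsto u-r\theta v$. Since the mass of the image does not depend on $r$ or $\theta$, H\"older's inequality gives a uniform lower bound, and a pigeonhole principle then treats several scaling factors at once.

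With a lattice as the second factor, the same lower bound is Blichfeldt's theorem. We apply H\"older's inequality instead to the positive measures that separate $\lambda_\theta$ from its extreme values. This controls $\widehat{\one_K}$ on several circles at once, and pigeonhole arguments in the rotation and in the radius show that it cannot be small on all of them. The step special to convex sets is Prop.~\ref{prop curv}.

Several other ingredients have precedents. Comparing the frequencies $m$ and $2m$ is a known device for smooth bodies (see \cite{BCGT15}), and Diophantine properties of the lengths of lattice vectors also play a role in Beck's work. Random perturbation combined with a large deviation bound is used in \cite{B87}, where the points rather than the set are perturbed. Lattice points near random curves are studied in \cite{Ma92}.
\end{remark}

\noindent{\bf Notation.} We write $\|t\|$ for the distance from $t$ to $\Z$. The relation $X\lesssim Y$ means $X\le CY$, with $C$ absolute unless stated otherwise, and $X\approx Y$ means $X\lesssim Y\lesssim X$. Put $\om_\beta=(\cos\beta,\sin\beta)$ and $\om_\beta^\perp=\om_{\beta+\pi/2}$. For $m\in\Z^2\setminus\{0\}$, let $\beta_m$ be its argument and $g(m)$ the greatest common divisor of its coordinates.

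If $h$ is a $2\pi$-periodic $C^2$ function with $p:=h+h''>0$, then $h$ is the support function of a convex body $K_h$ with radius of curvature $p$; see \cite{S14}. The boundary point $x(\beta)$ with outer normal $\om_\beta$ satisfies $x'(\beta)=p(\beta)\om_\beta^\perp$. The width in the direction $\om_\alpha$ is $w(\alpha)=h(\alpha)+h(\alpha+\pi)$. The depth of $x(\beta)$ below the support line with normal $\om_\alpha$ is
\begin{equation}\label{eqn depth}
t_\alpha(\beta):=h(\alpha)-\om_\alpha\cdot x(\beta)=\int_\alpha^\beta p(u)\sin(u-\alpha)\,du .
\end{equation}

\section{Proofs of Theorems \ref{main2} and \ref{main3}}\label{sec upper}

Both bodies will be given by random support functions. For $R,B\ge1$, call $h$ \emph{$(R,B)$-regular} if
$$B^{-1}R\le p\le BR\qquad\text{and}\qquad|p(\beta)-p(\beta')|\le BR\,|\beta-\beta'|^{1/2}.$$
We need the classical asymptotic formula for $\widehat{\one_K}$ (see \cite{He62}) under this weak smoothness assumption. It is proved in the Appendix, Sec.~\ref{sec app}.

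\begin{lemma}\label{lemma asymp}
If $h$ is $(R,B)$-regular and $\rho\ge1$, then
\begin{multline*}
\widehat{\one_{K_h}}(\rho\om_\alpha)=\frac1{2\pi\rho^{3/2}}\Big[p(\alpha)^{1/2}e\big(\tfrac38-\rho h(\alpha)\big)+p(\alpha+\pi)^{1/2}e\big(\rho h(\alpha+\pi)-\tfrac38\big)\Big]\\
+O_B\big(R^{1/4}\rho^{-7/4}\big).
\end{multline*}
\end{lemma}

This reduces the discrepancy to an exponential sum.

\begin{lemma}\label{lemma sum}
Fix $B\ge1$ and $0<\eta<1/4$. Let $R$ be large, and let $P$ be the least power of $2$ with $P\ge R^{1/2+\eta}$. There are numbers $c^\pm_m$, depending only on $R$ and satisfying $|c_m^\pm|\le|m|^{-3/2}$, such that for every $(R,B)$-regular $h$,
$$D(K_h)\lesssim_{B,\eta}R^{1/2}+\max_\pm\sup_{\theta,z}\Big|\sum_{0<|m|<P}c_m^\pm\,p(\theta+\beta_m)^{1/2}\,e\big(m\cdot z-|m|h(\theta+\beta_m)\big)\Big| .$$
\end{lemma}

\begin{proof}
Let $\epsilon=R^{-1/2}$, $K=K_h$ and $K^\pm=K_{h\pm\epsilon}$. The functions $h\pm\epsilon$ are $(R,2B)$-regular, and $|K^\pm|=|K|+O_B(R^{1/2})$. Fix a smooth radial $\varphi\ge0$ of integral $1$, supported in the unit disc, and put $\varphi_\epsilon=\epsilon^{-2}\varphi(\cdot/\epsilon)$. Then
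$$\one_{K^-}*\varphi_\epsilon\le\one_K\le\one_{K^+}*\varphi_\epsilon$$
everywhere. By Poisson summation, $N_K(\theta,\theta z)$ lies between the two numbers
$$|K^\pm|+\sum_{m\ne0}\widehat{\one_{K^\pm}}(\theta m)\,\widehat\varphi(\epsilon m)\,e(m\cdot z).$$
Insert Lemma \ref{lemma asymp}. The error terms add up to $O_B(R^{1/4}\epsilon^{-1/4})=O_B(R^{3/8})$. The terms with $|m|\ge P$ contribute $O_{B,\eta}(1)$, by the rapid decay of $\widehat\varphi$. Replacing $(p\pm\epsilon)^{1/2}$ by $p^{1/2}$ costs $O_B(1)$. Finally, the second main term for $m$ is the complex conjugate of the first main term for $-m$. The lemma follows with $c_m^\pm=|m|^{-3/2}\widehat\varphi(\epsilon m)e(\mp\epsilon|m|)$.
\end{proof}

Fix a smooth $b:\R\to[0,1]$, supported in $[-1,1]$, with $\sum_{k\in\Z}b(x-k)=1$. For an integer $n\ge4$ and $0\le k<n$, let $b_{n,k}$ be the $2\pi$-periodization of $b(n\beta/2\pi-k)$. Its support lies in an arc $I_{n,k}$ of length $4\pi/n$, and at each point some $b_{n,k}$ is at least $1/2$. Let $\xi_{n,k}$ be independent random variables with a common smooth density supported in $[-1,1]$, and set
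$$W_n=\sum_k\xi_{n,k}\,b_{n,k}.$$
For every outcome, $|W_n|\le1$ and $\|W_n\|_{C^s}\lesssim n^s$ for $0\le s\le3$, where $C^s$ denotes the H\"older scale.

\begin{lemma}\label{lemma random}
Let $Q,G,T\ge1$ and $\theta\in\R$. Let $\cM$ be a set of lattice points with $Q\le|m|<2Q$ and $g(m)\le G$. Consider
$$X=\sum_{m\in\cM}c_m\,\big(y_m+q(W_n+W_n'')(\theta+\beta_m)\big)^{1/2}\,e\big(-t_mW_n(\theta+\beta_m)\big).$$
Here the constants satisfy $|c_m|\le Q^{-3/2}$, $t_m\ge T$ and $|q|n^2\le1$, and the expression under the square root lies in $[1/2,2]$ for every outcome. Then $|\E X|\lesssim_JQ^{1/2}T^{-J}$ for every $J$, and
$$\Prob\big(|X-\E X|\ge y\big)\le4\exp(-cy^2/V),\qquad V=\frac{\log 2G}{Q}+\frac Qn ,$$
where $c>0$ is absolute.
\end{lemma}

\begin{proof}
Given $m$, choose $k$ with $b_{n,k}(\theta+\beta_m)\ge1/2$ and integrate by parts $J$ times in $\xi_{n,k}$. The phase is linear in this variable, with slope at least $T/2$ in modulus, and the square root has bounded derivatives. So each of the $O(Q^2)$ terms has expectation $O_J(Q^{-3/2}T^{-J})$.

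For the second claim we use McDiarmid's inequality \cite{McD89}. It states that if a real function $Y$ of independent variables changes by at most $d_k$ when the $k$-th variable is changed, then $\Prob(|Y-\E Y|\ge y)\le2\exp(-2y^2/\sum d_k^2)$. For the real and imaginary parts of $X$ we may take $d_k=3Q^{-3/2}\nu_k$, where $\nu_k$ is the number of $m\in\cM$ with $\theta+\beta_m\in I_{n,k}$. The arcs have bounded overlap, so
$$\sum_k\nu_k^2\lesssim\#\big\{(m,m')\in\cM^2:\ |\det(m,m')|\le16\pi Q^2/n\big\}.$$
Fix $m$ and let $g=g(m)$. The determinant is a multiple of $g$, so it takes $O(1+Q^2/(ng))$ values. Each value confines $m'$ to a line on which lattice points are $|m|/g$ apart, leaving $O(g)$ choices. Since $O(Q^2/g^2)$ points $m\in\cM$ have $g(m)=g$, we get
$$\sum_k\nu_k^2\lesssim\sum_{m\in\cM}\big(g(m)+Q^2/n\big)\lesssim Q^2\log2G+Q^4/n .$$
Hence $\sum d_k^2\lesssim V$.
\end{proof}

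Below, $Q$ runs over the powers $1,2,4,\dots$ that are less than $P$.

\begin{proof}[Proof of Thm.~\ref{main2}]
Let $A=\pi R^2$. We may assume that $R$ is large, since otherwise a disc will do. Take $\eta=1/100$, so that $P\approx R^{0.51}$. Put $n(Q)=4\lceil Q^{9/8}\rceil$; these integers are distinct. Define
$$\psi=\sum_QQ^{-7/8}\,W_{n(Q)} .$$
For every outcome,
$$|\psi|\le3,\qquad|\psi''|\lesssim P^{11/8}\lesssim R^{0.71},\qquad\|\psi\|_{C^{5/2}}\lesssim P^{31/16}\lesssim R^{0.99}.$$
So, for $|r-R|\le3$, the function $h=r+\psi$ is $(R,2)$-regular and $p^{1/2}=R^{1/2}+O(R^{0.21})$. Replacing $p^{1/2}$ by $R^{1/2}$ in Lemma \ref{lemma sum} costs $O(R^{0.21}P^{1/2})=O(R^{1/2})$. Therefore
\begin{equation}\label{eqn blocks}
D(K_{r+\psi})\lesssim R^{1/2}\Big(1+\max_\pm\sum_Q\sup_{\theta,z}|F_Q^\pm|\Big),
\end{equation}
where
$$F_Q^\pm=\sum_{Q\le|m|<2Q}c_m^\pm\,e\big(m\cdot z-|m|r-|m|\psi(\theta+\beta_m)\big).$$

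To avoid a factor $\log R$, we discard the fine scales that $F_Q^\pm$ does not see. Let $\widetilde F_Q^\pm$ be the same sum with $\psi$ replaced by
$$\psi_Q=\sum_{Q'\le Q^2}Q'^{-7/8}W_{n(Q')}.$$
As $|\psi-\psi_Q|\lesssim Q^{-7/4}$, we have $|F_Q^\pm-\widetilde F_Q^\pm|\lesssim Q^{-1/4}$. As $|\psi_Q'|\lesssim Q^{1/2}$, the function $\widetilde F_Q^\pm$ has Lipschitz constant $O(Q^2)$ in
$$(\theta,z,r)\in[0,2\pi]\times[0,1]^2\times[R-3,R+3].$$
Its supremum is thus within $O(Q^{-1})$ of its maximum over a fixed net of mesh $Q^{-3}$, which has $O(Q^{12})$ points.

At a point of the net, condition on all the $W_n$ except $W_{n(Q)}$. Apply Lemma \ref{lemma random} with $q=0$, $y_m=1$, $T=Q^{1/8}$ and $G=2Q$. The conditional mean is $O(Q^{-1})$, and $V\lesssim Q^{-1/8}$. So, for $Y\ge1$,
$$|\widetilde F_Q^\pm|\le YQ^{-1/32}+O(Q^{-1})$$
except with probability at most $4\exp(-c'Y^2Q^{1/16})$. If $Y$ is a large absolute constant, the sum of these probabilities over both signs, all $Q$ and all net points is less than $1$. Choose an outcome that avoids every exceptional event. By \eqref{eqn blocks}, $D(K_{r+\psi})\lesssim R^{1/2}$ for all $|r-R|\le3$.

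The body $K_{R-3+\psi}$ is contained in the disc of radius $R$ about the origin, and $K_{R+3+\psi}$ contains that disc. By continuity, some such $r$ gives area exactly $A$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main3}]
Choose $s,\tau$ with $2+\sigma<s<3$ and $1/3<\tau<1/s$, and put $\eta=(3\tau-1)/4$. Let
$$h=1+\kappa\sum_{n=4,8,16,\dots}n^{-s}\,W_n,\qquad K=K_h .$$
Here $0<\kappa\le1$ is so small that $1/2\le p\le2$ for every outcome. Implied constants may depend on $\sigma,s,\tau,\kappa$. The series converges in $C^{2,\sigma}$, so the boundary of $K$ has the required smoothness.

Let $R$ be a large power of $2$ and $R\le r\le2R$. Then $rh$ is $(R,B)$-regular for a fixed $B$. Put $H=(\log R)^{1/2}$. By Lemma \ref{lemma sum}, it suffices to show that almost surely, for all large $R$ and both signs,
\begin{equation}\label{eqn goal}
\sup_{\theta,z,r}\Big|\sum_{0<|m|<P}c_m^\pm\,p(\theta+\beta_m)^{1/2}\,e\big(m\cdot z-r|m|h(\theta+\beta_m)\big)\Big|\lesssim H^{1/2}.
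\end{equation}
The terms with $|m|/g(m)\le H$ contribute at most a constant times
$$\sum_{g\ge1}g^{-3/2}\sum_{0<|m'|\le H}|m'|^{-3/2}\lesssim H^{1/2}.$$
Split the other terms into blocks $X_Q$ according to $Q\le|m|<2Q$. A nonempty block has $Q>H/2$, and its terms satisfy $g(m)\le G:=2Q/H$.

Fix $Q$ and $(\theta,z,r)$, and choose a power of two $n\approx(RQ)^\tau$. Condition on all the random functions except $W_n$. Lemma \ref{lemma random} applies with $q=\kappa n^{-s}$ and
$$t_m=\kappa r|m|n^{-s}\gtrsim R^{1-s\tau}.$$
The conditional mean of $X_Q$ is therefore $O(R^{-1})$. Also
$$Q/n\lesssim R^{(1/2+\eta)(1-\tau)-\tau}\le R^{-\eta}.$$
Consequently, except with probability $O(R^{-50})$,
\begin{equation}\label{eqn XQ}
|X_Q|\lesssim H\Big(\frac{\log(4Q/H)}Q+R^{-\eta}\Big)^{1/2}.
\end{equation}

Take a net of mesh $R^{-10}$ in $[0,2\pi]\times[0,1]^2\times[R,2R]$; it has $O(R^{41})$ points. Since $p$ is H\"older of order $1/2$ and $h$ is Lipschitz, moving $(\theta,z,r)$ to the nearest net point changes $X_Q$ by $O(R^{-1})$. So, except with probability $O(R^{-8})$, the bound \eqref{eqn XQ} holds for all $Q,\theta,z,r$ and both signs. Its sum over $H/2<Q<P$ is $O(H^{1/2})$. The Borel--Cantelli lemma now gives \eqref{eqn goal}. Bounded values of $r$ are absorbed in $C_K$.

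For the last assertion, let $K=K_h$ be any body with such a boundary. Then $rh$ is $(r,B)$-regular for a fixed $B$, and constants may now depend on $K$. Let $H$ be a large integer, and let $\mu\ge0$ be the Fej\'er kernel on $\R^2/\Z^2$ with
$$\widehat\mu(m)=(1-|m_1|/H)_+(1-|m_2|/H)_+ .$$
By Dirichlet's approximation theorem there is $r=jH$, with $1\le j\le100^{4H^2}$, such that $\|r|m|h(\beta_m)\|\le1/100$ whenever $m\ne0$ and $\widehat\mu(m)\ne0$. For these $m$, Lemma \ref{lemma asymp} gives
$$-\operatorname{Re}\widehat{\one_{rK}}(m)\gtrsim r^{1/2}|m|^{-3/2},$$
because $\cos(3\pi/4)<0$ and $r\ge H$ is large. Averaging $|rK|-N_{rK}(0,z)$ against $\mu$ and using \eqref{eqn coeff}, we obtain
$$D_-(rK)\gtrsim r^{1/2}H^{1/2}\gtrsim r^{1/2}(\log r)^{1/4}.$$
These $r$ tend to infinity with $H$.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sec lower}

Fix $\theta$. The two functions
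$$|K|+D_+(K)-N_K(\theta,\cdot)\qquad\text{and}\qquad N_K(\theta,\cdot)-|K|+D_-(K)$$
are nonnegative. Their integrals over a period cell are $D_+(K)$ and $D_-(K)$, independently of $\theta$. Pair them with a nontrivial character and use H\"older's inequality with exponents $1$ and $\infty$. By \eqref{eqn coeff},
\begin{equation}\label{eqn Holder}
|\widehat{\one_K}(\theta m)|\le\min\big(D_+(K),D_-(K)\big),\qquad m\in\Z^2\setminus\{0\}.
\end{equation}

Let $\cR$ consist of the sixteen numbers $\sqrt n$, where $n$ divides $2210=2\cdot5\cdot13\cdot17$. Each such $n$ is a sum of two squares, so $\rho$ and $2\rho$ are lengths of lattice vectors for all $\rho\in\cR$. Define
$$M=\max\big\{|\widehat{\one_K}(\xi)|:\ |\xi|\in\cR\cup2\cR\big\},\qquad L=\diam K .$$
Since $L\ge|K|^{1/2}$, by \eqref{eqn Holder} it is enough to prove that
\begin{equation}\label{eqn key}
M\gtrsim\min\big(|K|,L^{1/2}\big)
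\end{equation}
whenever $L$ exceeds an absolute constant. The quantities $M$, $|K|$ and $L$ are continuous in the Hausdorff metric. We may therefore assume that $K=K_h$ with $h$ smooth and $p>0$.

The contributions of opposite sides of $K$ to $\widehat{\one_K}$ can cancel. The next statement bounds $M$ from below by an integral in which nothing cancels.

\begin{proposition}\label{prop curv}
For $\rho\in\cR$ and $\alpha\in\R$, put
$$\Phi_{\rho,\alpha}(t)=\sin^2(\pi\rho t)\,\sin^2\big(\pi\rho(w(\alpha)-t)\big).$$
Then
$$\int_0^{2\pi}\frac{\Phi_{\rho,\alpha}\big(t_\alpha(\beta)\big)}{\sin^2(\beta-\alpha)}\,d\beta\lesssim M .$$
\end{proposition}

We prove this in the next section. For bodies with a long, nearly flat side we also need a standard Diophantine fact, proved in the Appendix.

\begin{lemma}\label{lemma dioph}
If $u\ge1/8$, then $\max_{\rho\in\cR}\|\rho u\|\gtrsim u^{-1/15}$.
\end{lemma}

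If $w(\alpha)\le1/4$ for some $\alpha$, then the values of $e(-\om_\alpha\cdot x)$ on $K$ lie in an arc of length $\pi/2$. In that case $M\ge|K|/\sqrt2$, and \eqref{eqn key} holds. So assume that $w>1/4$ everywhere.

For an arc $J$ of directions, let $s(J)=\int_Jp$ be the length of the corresponding part of $\partial K$. Put
$$n=\lceil L^{1/2}\rceil,\qquad\delta=2\pi/n\approx L^{-1/2}.$$

\medskip
\noindent{\bf Case 1: some arc $J$ of length $3\delta$ has $s(J)\ge L/20$.}
Let $S(\tau)$ be the maximum of $s$ over arcs of length $\tau$, and let $c_0=1/1000$. The function $\tau S(\tau)$ is continuous, vanishes at $0$, and is $\gtrsim L^{1/2}$ at $3\delta$. So there is $\tau<3\delta$ with $\tau S(\tau)=c_0$. Covering $J$ by at most $6\delta/\tau$ arcs of length $\tau$ gives $L/20\le6c_0\delta/\tau^2$. Hence
$$\tau\lesssim L^{-3/4}.$$

Choose $a$ with $s([a,a+\tau])=c_0/\tau$, and put $\alpha=a-\tau$. For $a+\tau\le\beta\le a+2\tau$, formula \eqref{eqn depth} shows that $t=t_\alpha(\beta)$ satisfies
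$$\frac{c_0}2\le\frac{c_0}\tau\sin\tau\le t\le3\tau\cdot\frac{3c_0}\tau=9c_0 .$$
All $\rho\in\cR$ lie in $[1,48]$, so $c_0/2\le\rho t\le1/2$ and $\sin^2(\pi\rho t)\gtrsim1$. Moreover $1/8\le w(\alpha)-t\le L$. By Lemma \ref{lemma dioph},
$$\sum_{\rho\in\cR}\Phi_{\rho,\alpha}(t)\gtrsim L^{-2/15}.$$
These $\beta$ fill an arc of length $\tau$ on which $|\sin(\beta-\alpha)|\le3\tau$. Summing Prop.~\ref{prop curv} over $\rho$, we get
$$M\gtrsim\tau^{-1}L^{-2/15}\gtrsim L^{3/4-2/15}\ge L^{1/2}.$$

\medskip
\noindent{\bf Case 2: every arc $J$ of length $3\delta$ has $s(J)<L/20$.}
We will find three well separated pieces of $\partial K$ whose normals are nearly parallel.

The curve $y(\beta)=x(\beta)-x(\beta+\pi)$ has speed $p(\beta)+p(\beta+\pi)$. It passes through a point of modulus $L$ and through the negative of that point. Hence it contains a piece of length $L/2$ on which $|y|\ge L/2$. Divide the circle of directions into $n$ arcs of length $\delta$. One of them, $I$, accounts for length at least $L/(2n)$ of this piece. After replacing $I$ by $I+\pi$ if necessary, we have
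$$s(I)\ge\frac L{4n}\gtrsim\delta^{-1},\qquad|y(\beta_*)|\ge\frac L2\ \text{ for some }\beta_*\in I .$$

Put $J_1=I-\delta$, $J_2=I+\delta$ and $J_3=I+\pi$. Fix $\beta_i\in J_i$ and write $x_i=x(\beta_i)$. By the hypothesis of this case, $x_1$ and $x_2$ are within $L/20$ of $x(\beta_*)$, and $x_3$ is within $L/20$ of $x(\beta_*+\pi)$. Thus
\begin{equation}\label{eqn far}
|x_1-x_3|,\ |x_2-x_3|\ge L/3\gtrsim\delta^{-2}.
\end{equation}
Also, for every $\alpha\in I$,
\begin{equation}\label{eqn near}
\om_\alpha^\perp\cdot(x_2-x_1)=\int_{\beta_1}^{\beta_2}p(u)\cos(u-\alpha)\,du\ge\tfrac12s(I)\gtrsim\delta^{-1}.
\end{equation}
We claim that, for $0<\eta<1/2$ and $i\ne j$,
\begin{equation}\label{eqn sublevel}
\big|\{\alpha\in I:\ \|\om_\alpha\cdot(x_i-x_j)\|\le\eta\}\big|\lesssim\eta^{1/2}\delta .
\end{equation}

Suppose first that $G$ is a function on an interval of length at most $\delta$, with $G'$ monotone and $|G'|\ge\Lambda$. The push-forward of Lebesgue measure under $G$ has a density which is monotone on its support, is at most $1/\Lambda$, and has integral at most $\delta$. Its suprema over the intervals $[k-\frac12,k+\frac12]$, $k\in\Z$, therefore add up to at most $\delta+2/\Lambda$. It follows that
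\begin{equation}\label{eqn mono}
|\{\|G\|\le\eta\}|\le2\eta(\delta+2/\Lambda).
\end{equation}

Now take $G(\alpha)=\om_\alpha\cdot(x_i-x_j)$. Its derivative $\om_\alpha^\perp\cdot(x_i-x_j)$ is monotone on each of at most two subarcs covering $I$. For the pair $\{1,2\}$, \eqref{eqn near} lets us apply \eqref{eqn mono} with $\Lambda\approx\delta^{-1}$. For the other two pairs, remove from $I$ the points within $\eta^{1/2}\delta$ of a zero of $G'$. On the rest, \eqref{eqn far} lets us apply \eqref{eqn mono} with $\Lambda\approx\eta^{1/2}\delta^{-1}$. This proves \eqref{eqn sublevel}.

Fix an absolute $\eta$ so small that each of the three sets in \eqref{eqn sublevel} has measure at most $\delta/6$. Then, for at least half of the $\alpha\in I$, the three depths $t_\alpha(\beta_i)$ are pairwise more than $\eta$ apart modulo $1$. The function $\Phi_{1,\alpha}$ has only the two zeros $0$ and $w(\alpha)$ modulo $1$. By the pigeonhole principle, one of the three depths is at distance at least $\eta/2$ from both. For such $\alpha$,
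$$\sum_{i=1}^3\Phi_{1,\alpha}\big(t_\alpha(\beta_i)\big)\ge\eta^4 .$$
Average over $\alpha\in I$ and $(\beta_1,\beta_2,\beta_3)\in J_1\times J_2\times J_3$. We find one $\alpha\in I$ for which
$$\sum_{i=1}^3\int_{J_i}\Phi_{1,\alpha}\big(t_\alpha(\beta)\big)\,d\beta\ge\tfrac12\eta^4\delta .$$
On each $J_i$ we have $|\sin(\beta-\alpha)|\le2\delta$, so Prop.~\ref{prop curv} gives $M\gtrsim\delta^{-1}\approx L^{1/2}$.

\medskip
Thus \eqref{eqn key} holds in all cases, and only Prop.~\ref{prop curv} remains to be proved.

\section{Proof of Proposition \ref{prop curv}}\label{sec prop}

Fix $\alpha$ and write $w=w(\alpha)$. For $0\le t\le w$, let $\ell(t)$ be the length of the chord $\{x\in K:\ \om_\alpha\cdot x=h(\alpha)-t\}$. Its endpoints are $x(\alpha\pm u_\pm)$, where $u_\pm=u_\pm(t)\in[0,\pi]$, and
\begin{equation}\label{eqn chord}
t=\int_0^{u_\pm}p(\alpha\pm u)\sin u\,du,\qquad\ell(t)=\sum_\pm\int_0^{u_\pm}p(\alpha\pm u)\cos u\,du .
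\end{equation}
Differentiating for $0<t<w$ gives
\begin{equation}\label{eqn ell}
\ell'=\sum_\pm\cot u_\pm,\qquad\ell''=-\sum_\pm\frac{u_\pm'}{\sin^2u_\pm}=-\sum_\pm\frac1{p(\alpha\pm u_\pm)\sin^3u_\pm}.
\end{equation}
These formulas require only that $p$ be continuous and positive.

Write $\Phi=\Phi_{\rho,\alpha}$. The function $\ell$ vanishes at $0$ and $w$, and $\ell'$ grows there like the inverse square root of the distance to the endpoint. Since $\Phi$ has double zeros at both endpoints, we may integrate by parts twice without boundary terms. Changing variables from $t$ to $u_\pm$, we obtain
\begin{equation}\label{eqn identity}
-\int_0^w\ell\,\Phi''\,dt=-\int_0^w\ell''\,\Phi\,dt=\int_0^{2\pi}\frac{\Phi(t_\alpha(\beta))}{\sin^2(\beta-\alpha)}\,d\beta .
\end{equation}

On the other hand, $\Phi''$ is a linear combination of the four functions $e(k\rho t)$, $k=\pm1,\pm2$, with coefficients bounded by an absolute constant. For each of them,
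$$\int_0^w\ell(t)\,e(k\rho t)\,dt=e\big(k\rho h(\alpha)\big)\,\widehat{\one_K}(k\rho\,\om_\alpha),$$
which has modulus at most $M$. So the left side of \eqref{eqn identity} is $O(M)$. This proves Prop.~\ref{prop curv}, and with it Thm.~\ref{main1}.

\section{Open questions}\label{sec open}

Moser's question makes sense for all measurable sets of finite area. The inequality \eqref{eqn Holder} holds for them too, but \eqref{eqn identity} is useful only because $\ell''$ has one sign. Does the excess tend to infinity with the area, uniformly over all measurable sets? Our argument does not decide this.

The construction in Thm.~\ref{main3} needs $1/3<\tau<1/s$, so it stops just short of boundaries of class $C^3$. In particular it says nothing about the disc itself. Is there a $C^\infty$ convex body of positive curvature with $D(rK)=O(r^{1/2+\epsilon})$ for every $\epsilon>0$?

\section{Appendix: Stationary phase and a Diophantine bound}\label{sec app}

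\begin{proof}[Proof of Lemma \ref{lemma asymp}]
Constants here depend on $B$. With $\ell$, $u_\pm$ and $w\approx R$ as in Sec.~\ref{sec prop}, one integration by parts gives
\begin{equation}\label{eqn parts}
\widehat{\one_{K_h}}(\rho\om_\alpha)=\frac i{2\pi\rho}\,e\big(-\rho h(\alpha)\big)\int_0^w\ell'(t)\,e(\rho t)\,dt .
\end{equation}
Let $0<t\le w/2$ and $p_0=p(\alpha)$. Since $p\approx R$, \eqref{eqn chord} shows that $u_\pm\approx(t/R)^{1/2}$ and $\pi-u_\pm\gtrsim1$. By the H\"older condition,
$$p(\alpha\pm u_\pm)=p_0\big(1+O(u_\pm^{1/2})\big),\qquad t=\tfrac12p_0u_\pm^2\big(1+O(u_\pm^{1/2})\big).$$
Substitute these into \eqref{eqn ell}. The function $E(t)=\ell'(t)-(2p_0/t)^{1/2}$ then satisfies
$$|E(t)|\lesssim R^{1/4}t^{-1/4},\qquad|E'(t)|\lesssim R^{1/4}t^{-5/4}.$$
Estimating directly for $t\le1/\rho$ and integrating by parts for larger $t$, we get
$$\int_0^{w/2}E(t)\,e(\rho t)\,dt=O\big(R^{1/4}\rho^{-3/4}\big).$$
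The Fresnel integral gives
$$\int_0^{w/2}(2p_0/t)^{1/2}\,e(\rho t)\,dt=(p_0/\rho)^{1/2}\,e(\tfrac18)+O(\rho^{-1}).$$
So the range $t\le w/2$ in \eqref{eqn parts} yields the first main term of the lemma, with an admissible error. Under $t\mapsto w-t$, the contribution of the range $t\ge w/2$ becomes the complex conjugate of the corresponding contribution for $\alpha+\pi$. This yields the second main term.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma dioph}]
Let $k_\rho$ be an integer nearest to $\rho u$, so that $|k_\rho|\lesssim u$. Let $H=\lceil Cu^{1/15}\rceil$, with $C$ a large absolute constant. As $(a_\rho)$ runs over $\{0,\dots,H\}^{16}$, the sum $\sum_\rho a_\rho k_\rho$ takes $O(Hu)$ values, which is fewer than $(H+1)^{16}$. By the pigeonhole principle there are integers $a_\rho$, not all zero, with $|a_\rho|\le H$ and $\sum_\rho a_\rho k_\rho=0$.

The elements of $\cR$ form a basis of the field $\mathbb Q(\sqrt2,\sqrt5,\sqrt{13},\sqrt{17})$, which has degree $16$. Hence $\gamma=\sum_\rho a_\rho\rho$ is a nonzero algebraic integer. Its conjugates are $O(H)$ and its norm has modulus at least $1$, so $|\gamma|\gtrsim H^{-15}$. Therefore
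$$uH^{-15}\lesssim u|\gamma|=\Big|\sum_\rho a_\rho(\rho u-k_\rho)\Big|\le16H\max_\rho\|\rho u\| .$$
Since $H\lesssim u^{1/15}$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B87} J. Beck, \emph{Irregularities of distribution. I}, Acta Math. {\bf 159} (1987), 1--49.

\bibitem{B88a} J. Beck, \emph{On a lattice point problem of L. Moser. I}, Combinatorica {\bf 8} (1988), 21--47.

\bibitem{B88b} J. Beck, \emph{On a lattice point problem of L. Moser. II}, Combinatorica {\bf 8} (1988), 159--176.

\bibitem{Bl14} H. F. Blichfeldt, \emph{A new principle in the geometry of numbers, with some applications}, Trans. Amer. Math. Soc. {\bf 15} (1914), 227--235.

\bibitem{BCGT15} L. Brandolini, L. Colzani, G. Gigante and G. Travaglini, \emph{$L^p$ and weak-$L^p$ estimates for the number of integer points in translated domains}, Math. Proc. Cambridge Philos. Soc. {\bf 159} (2015), 471--480.

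\bibitem{GILP15} A. Greenleaf, A. Iosevich, B. Liu and E. Palsson, \emph{A group-theoretic viewpoint on Erd\H{o}s--Falconer problems and the Mattila integral}, Rev. Mat. Iberoam. {\bf 31} (2015), 799--810.

\bibitem{GIM21} A. Greenleaf, A. Iosevich and S. Mkrtchyan, \emph{Existence of similar point configurations in thin subsets of $\R^d$}, Math. Z. {\bf 297} (2021), 855--865.

\bibitem{Ha16} G. H. Hardy, \emph{On Dirichlet's divisor problem}, Proc. London Math. Soc. (2) {\bf 15} (1916), 1--25.

\bibitem{He62} C. S. Herz, \emph{Fourier transforms related to convex sets}, Ann. of Math. {\bf 75} (1962), 81--92.

\bibitem{H03} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. (3) {\bf 87} (2003), 591--609.

\bibitem{K48} D. G. Kendall, \emph{On the number of lattice points inside a random oval}, Quart. J. Math. Oxford {\bf 19} (1948), 1--26.

\bibitem{Ma92} P. Major, \emph{Poisson law for the number of lattice points in a random strip with finite area}, Probab. Theory Related Fields {\bf 92} (1992), 423--464.

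\bibitem{McD89} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, Cambridge Univ. Press, 1989, 148--188.

\bibitem{N85} W. G. Nowak, \emph{An $\Omega$-estimate for the lattice rest of a convex planar domain}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 100} (1985), 295--299.

\bibitem{S14} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.

\end{thebibliography}

\end{document}
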